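\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\kk}{\Bbbk}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\ra}{\rightarrow}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\tS}{\tilde S}
\newcommand{\tC}{\tilde C}
\newcommand{\tM}{\tilde M}
\newcommand{\Der}{\mathrm{Der}}
\newcommand{\ks}{\mathrm{ks}}
\renewcommand{\qedsymbol}{Q.E.D.}
\newtheorem{teo}{Theorem}[section]
\newtheorem{df}[teo]{Definition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{oss}[teo]{Remark}
\newtheorem{prop}[teo]{Proposition}

\begin{document}
\title{Fibrations of genus 2 and the maximal number of moduli of a surface of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{A.M.S. Subject classifications: 14J29, 14J10, 14D06.}

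\begin{abstract}
We determine how many moduli a complex surface of general type can have when
$\chi=\chi(\hol_S)$ is large. The main results are:

1) The maximal number of moduli is exactly $7\chi+7$, and it is attained only on the
Noether line $K^2=2\chi-6$.

2) Every component of the moduli space of dimension at least $(7-\varepsilon)\chi$
parametrizes genus $2$ fibrations. Here $\varepsilon>0$ is an absolute constant.

3) Every surface of general type, without exception, has at most $7\chi+C$ moduli, for an
absolute constant $C$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A curve of genus $g\geq 2$ has $3g-3$ moduli. For a minimal surface $S$ of general type
there is no such formula. Its {\bf number of moduli} $m(S)$, the local dimension at $[S]$
of the Gieseker moduli space \cite{Gi}, is not determined by $\chi=\chi(\hol_S)$ and
$K^2=K_S^2$.

The lower bound $m(S)\geq 10\chi-2K^2$ goes back to Enriques. The problem of an upper bound
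was taken up by Castelnuovo \cite{Cas}, for irregular surfaces. Catanese \cite{Cat}
disproved the bound proposed by Castelnuovo, and gave the first general one, of the form
$10\chi+3K^2+const$. Sun \cite{Su} obtained $10\chi+\frac52K^2+4$, and Reider \cite{Re}
proved $h^1(T_S)\leq 9(3c_2-K^2)$ when $K$ is ample and $c_2\leq\frac38K^2$. The best
published general estimate that we know is the following.

\medskip
{\bf Theorem (Guerra--Pirola, \cite{GP})} {\it $m(S)\leq 11\chi+K^2$.}
\medskip

As $2\chi-6\leq K^2\leq 9\chi$, the right hand side lies between about $13\chi$ and
$20\chi$. The known families are much smaller, and the largest ones are fibred in curves of
genus $2$.

Genus $2$ fibrations $f:S\ra B$ are described by the structure theorem of Catanese and
Pignatelli \cite{CP}. One of its data is an effective divisor on $B$, whose degree $\tau$
satisfies Horikawa's formula
\[
K^2=2\chi+6(b-1)+\tau ,\qquad b=g(B).
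\]
For $b=\tau=0$ one finds the surfaces on the Noether line, classified by Horikawa \cite{Ho};
they give families of dimension $7\chi+7$. For $p_g=q=1$ and $\tau=0,1$ the moduli spaces
discussed in \cite{CP} have dimension $7$, respectively $5$. All three numbers are values of
$7\chi-7(b-1)-2\tau$. We show that, for large $\chi$, no surface of general type does
better than the genus $2$ fibrations.

\medskip
{\bf Theorem \ref{gap}} {\it There are constants $\varepsilon>0$ and $\chi_0$ with the
following property. Let $\MM$ be an irreducible component of the moduli space of surfaces of
general type, with $\chi\geq\chi_0$ and $\dim\MM\geq(7-\varepsilon)\chi$. Then the general
surface of $\MM$ has a genus $2$ fibration, and
$$\dim\MM\leq 7\chi-7(b-1)-2\tau .$$}

{\bf Theorem \ref{main}} {\it For each sufficiently large $\chi$, the maximum of $m(S)$ over
all minimal surfaces of general type with $\chi(\hol_S)=\chi$ is $7\chi+7$. It is attained
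only if $K^2=2\chi-6$. In particular there is a constant $C$ such that $m(S)\leq 7\chi+C$
for all surfaces of general type.}
\medskip

No assumption is made on the irregularity or on the canonical system. We have not computed
$\varepsilon$, $\chi_0$ or $C$. Some restriction on $\chi$ is needed for the value
$7\chi+7$: double planes branched in degree $8$ and $10$ have $\chi=4$ and $7$, and depend
on $36$ and $57$ moduli. This suggests two questions.

\medskip
{\bf Problem I:} Is $m(S)\leq 7\chi+8$ for every surface of general type?

{\bf Problem II:} Does every $\varepsilon<1$ work in the first assertion of Theorem
\ref{gap}? Hyperelliptic fibrations of genus $3$ give families of dimension
$6\chi+O(1)$.
\medskip

We now outline the proof. Hyperelliptic fibrations of bounded genus are treated in section
\ref{hyp}, by estimating the obstruction space of the branch curve. On any other surface,
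many moduli produce many $1$-forms twisted by the moving part of $|K|$. In section
\ref{forms} we evaluate these forms on the base locus of a canonical pencil. This is enough,
up to one limit case, when the canonical map is not birational (section \ref{nonbir}). When it
is birational (section \ref{bir}), multiplication by canonical forms shows that the first
two infinitesimal neighbourhoods of a canonical curve have few moduli, and that few
deformations leave them fixed.

Several tools come from earlier work. The estimate of twisted $1$-forms by restriction to
curves, semistability and Hopf's lemma is the method of \cite{Cat,GP,Su}. Lemma
\ref{sheets} uses Harder--Narasimhan slopes in the manner of Xiao \cite{Xi}. Twisted normal
fields appear in the extension theory of Zak and L'vovsky \cite{Lv}, and our treatment of
their torsion follows an idea of Arbarello and Cornalba \cite{AC}.

\section{Generalities on surfaces and their moduli}

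Let $\MM$ be an irreducible component of the moduli space, and $m=\dim\MM$. Choose a family
of minimal surfaces over a variety $T$, with $T\ra\MM$ dominant and generically finite. Let
$\kk$ be an algebraic closure of $\CC(T)$. From now on $S$ is the geometric generic fibre, a
surface over $\kk$. As $\kk\cong\CC$ abstractly, the usual theorems apply to it. We write
$K=K_S$ and $\Omega=\Omega^1_{S/\kk}$.

The $\kk$-vector space $\Der$ of $\CC$-derivations of $\kk$ has dimension $m$. On a smooth
$\kk$-variety $X$, each $\partial\in\Der$ extends locally to derivations $\partial_\alpha$ of
$\hol_X$, which can be chosen tangent to a given smooth divisor. The differences
$\partial_\alpha-\partial_{\alpha'}$ represent the Kodaira--Spencer class
$\ks(\partial)\in H^1(T_X)$.

\begin{lem}\label{rigid}
If $\partial$ extends to a derivation of $\hol_X$, for some projective (possibly singular)
surface $X$ birational to $S$, then $\partial=0$. In particular $\ks$ is injective for every
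smooth projective model of $S$.
\end{lem}
\begin{proof}
Spread $X$ out to a projective family over a variety generically finite over $T$. The
extension is a vector field on the total space which lifts the vector field $\partial$. Its
flow identifies the fibres along the integral curves of $\partial$. These curves are
therefore contracted in $\MM$.
\end{proof}

Besides $2\chi-6\leq K^2\leq 9\chi$ and Kawamata--Viehweg vanishing, we use the following
known facts (cf. \cite{BHPV,ACGH}).

\begin{itemize}
\item[(F1)] A line bundle $P\subset\Omega$ is not big \cite{Bo}, and $2KP\leq K^2$
\cite{En}. If $Y$ is a nonruled surface, $N$ is nef and $P\subset\Omega^1_Y$, then
$NP\leq NK_Y$ \cite{Mi}.
\item[(F2)] (Hopf's lemma) For nonzero spaces $U,U'$ of sections of line bundles on an
integral variety, $\dim UU'\geq\dim U+\dim U'-1$. Hence a space of sections of a rank $2$
bundle $E$ either lies in a rank one subsheaf or has dimension at most $h^0(\det E)+1$.
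\item[(F3)] (Hodge index) For nef classes, $D_1^2\,(D_2D_3)\leq 2(D_1D_2)(D_1D_3)$.
\item[(F4)] (Clifford and Riemann--Roch) If $\deg L\geq-2$ on a smooth curve of genus $g$, then
$h^0(L)\leq\max\{\frac12\deg L,\ \deg L-g+1\}+1$.
\item[(F5)] (Miyaoka--Mori \cite{MM}) If $N$ is big and semiample on a smooth surface $Y$ and
$K_YN<0$, then $Y$ is covered by rational curves of $N$-degree at most $4N^2/(-K_YN)$.
\end{itemize}

Part 1) of the next lemma is essentially in \cite{Su}.

\begin{lem}\label{noether}
Assume $K^2\geq5$.

1) If $D$ is effective, then $h^0(D)\leq\max\{\frac{KD}2,\frac{(KD)^2}{2K^2}\}+2$. If $S$
has no genus $2$ fibration, $\frac{KD}2$ can be replaced by $\frac{KD}3$.

2) If $P\subset\Omega$ is a line bundle, then $h^0(K+P)\leq K^2+2$.
\end{lem}
\begin{proof}
Let $\Lambda$ be the moving part of $|D|$. If it is composed with a pencil of curves $F$, then
$KD\geq(h^0(D)-1)KF$. If $KF\leq2$, the index theorem gives $F^2=0$, so $KF=2$ and $F$ has genus $2$.
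If $\Lambda$ is not composed with a pencil, Clifford's theorem gives
$\Lambda^2\geq 2h^0(D)-4$. This and the index theorem prove 1).

For $D=K+P$ we have $K\Lambda\leq\frac32K^2$ by (F1), which settles the case of a pencil.
Moreover $\Lambda-K$ is not big, so $K(\Lambda-K)\leq0$ or $(\Lambda-K)^2\leq0$. In both cases
$\Lambda^2\leq2K^2$.
\end{proof}

\begin{df}
A {\bf critical sequence} is a sequence of components with $\chi\ra\infty$ and
$\liminf m/\chi\geq7$. Along such a sequence we write $a\les a'$ if $a\leq a'+o(\chi)$, and
$a\approx a'$ if $a-a'=o(\chi)$.
\end{df}

We pass freely to subsequences and discard finitely many terms. Thus a critical sequence may be
assumed to be of one of three types:
\begin{itemize}
\item[(H)] $S$ has a hyperelliptic fibration of fixed genus $g\geq2$;
\item[(N)] $S$ has a nonhyperelliptic fibration of fixed genus $g\geq3$;
\item[(G)] the least genus of a fibration on $S$ tends to infinity (it is $\infty$ if there is
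no fibration).
\end{itemize}
By (F3), two distinct fibrations of bounded genus bound $K^2$. So in types (N) and (G) there is
no genus $2$ fibration.

\begin{lem}\label{noruling}
Consider a sequence of type {\rm (G)}.

1) Let $\pi:\tS\ra S$ be birational and $\psi:\tS\ra Y$ a surjective morphism to a smooth surface. Let
$N$ be a semiample $\mathbb Q$-divisor on $Y$, with $N^2\geq\chi/2$ and $\pi^*K-\psi^*N$
effective up to numerical equivalence. Then $K_YN\ges0$.

2) The canonical image $\Sigma$ of $S$ is a surface, and $\deg\Sigma\ges2p_g$.
\end{lem}
\begin{proof}
A curve $F$ through a very general point of $S$, with $KF$ bounded, has $F^2=0$ by the index
theorem. It is then a fibre of a fibration of bounded genus, so no such curve exists.

1) The degree of $\psi$ is at most $K^2/N^2\leq18$. If the assertion fails, (F5) gives covering
curves on $\tS$ of bounded $\psi^*N$-degree. By (F3) they have bounded $\pi^*K$-degree, a
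contradiction.

2) A canonical pencil has $KF\leq K^2/(p_g-1)$, so $\Sigma$ is a surface. Apply 1) to the
hyperplane class on a resolution of $\Sigma$. A general hyperplane section then has geometric
genus $\ges\frac12\deg\Sigma$, and (F4) gives $p_g\les\frac12\deg\Sigma$.
\end{proof}

\section{Hyperelliptic fibrations: the count of moduli}\label{hyp}

Let first $\iota$ be any involution of $S$, with fixed curve $R$ and $\tau$ isolated fixed
points. Blow up these points and let $Y$ be the smooth quotient. The branch curve is a
disjoint union $\Delta+A$, where $\Delta\cong R$ and $A$ consists of $\tau$ $(-2)$-curves
$A_i$. The class $N=K_Y+\frac12\Delta$ pulls back to $K$. Set
\[
c=\chi(\hol_Y),\quad \nu=8c-K_Y^2,\quad a=KR=N\Delta,\quad s=R^2=\tfrac12\Delta^2,
\]
and define $h$ by
\begin{equation}\label{defh}
K^2=2\chi-6c+\tau+2h .
\end{equation}
The formula for $\chi$ of a double cover, and the equality $K^2=2N^2$, give
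\begin{equation}\label{as}
\begin{gathered}
a=4\chi-8c+\tau,\qquad s=6\chi+6c+\tau-2h-2\nu,\\
K_Y\Delta=a-s=2(\nu+h-\chi-7c),\qquad K_YN=\tfrac12(K^2-a).
\end{gathered}
\end{equation}

\begin{prop}\label{inv}
Let $\eta=h^0(\Omega^1_Y(\log(\Delta+A))\otimes K_Y)$ and assume $K^2\geq5$. Then
\[
m\leq h^1(T_Y(-\log(\Delta+A)))=7\chi+7c-\nu-3h+\eta,
\]
\[
\eta\leq\max\{\chi-4c+\tau+3h,\ K^2\}+2 .
\]
\end{prop}
\begin{proof}
A derivation of $\hol_Y$ tangent to the branch curve lifts to the double cover. So
$T_Y(-\log(\Delta+A))$ has no sections, and $\Der$ injects into its $H^1$ by Lemma
\ref{rigid}. Its $h^2$ is $\eta$. The opposite of its Euler characteristic is
\[
-\chi(T_Y)+\chi(\hol_\Delta(\Delta))-\tau=2\nu-6c+\tfrac12(3s-a)-\tau=7\chi+7c-\nu-3h .
\]

The sections counted by $\eta$ pull back to sections of $\Omega(K)$. If they lie in a rank one
subsheaf, Lemma \ref{noether} applies. Otherwise $\eta\leq h^0(3K_Y+\Delta+A)+1$ by (F2). Here $A$
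is a fixed part, and vanishing gives
$h^0(K_Y+2N)=c+K_YN+2N^2=\chi-4c+\tau+3h$.
\end{proof}

For the rest of the section $\iota$ is the hyperelliptic involution of a genus $g$ fibration
$S\ra B$. Then $Y$ is ruled over $B$, with fibre $F$, and $c=1-b\leq1$. It is obtained from a
$\PP^1$-bundle by $\nu$ blow ups. Set $n=\Delta F=2g+2$.

\begin{lem}\label{lattice}
If $g=2$, then $h=0$ and $\nu\geq2\tau$. If $g\geq3$, then
\[
h\geq\frac{n-6}{n-2}\,\big(\chi-(n-1)c+\tau\big),
\]
except that for $n=8$ the term $\tau$ must be replaced by $\tau/2$.
\end{lem}
\begin{proof}
Let $E_1,\dots,E_\nu$ be the total transforms of the exceptional curves, and $k_j=\Delta E_j$.
Since $N$ is nef and $E_j$, $F-E_j$ are effective, $2\leq k_j\leq n-2$. On a $\PP^1$-bundle $Y_0$ every
divisor $D$ of fibre degree $n$ satisfies $nK_{Y_0|B}D+D^2=0$. Hence
$n(K_Y+2cF)\Delta+\Delta^2=\sum k_j(n-k_j)$. By \eqref{as} this reads
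\begin{equation}\label{theta}
(2n-4)h=(2n-12)\big(\chi-(n-1)c\big)+\sum_j(k_j-2)(n-k_j-2)-2\tau .
\end{equation}

Each $A_i$ is a vertical $(-2)$-curve, so its class is $E_j-E_l$ or $F-E_j-E_l$. Two of the
disjoint curves $A_i$ involve disjoint sets of indices, unless they form a {\it pair}
$\{E_j-E_l,\ F-E_j-E_l\}$. Recall that $\Delta A_i=0$ and that $(\Delta+A)E_j$ is even. It follows
that $k_j$ is odd exactly when $j$ occurs in an unpaired curve, and that for a pair
$k_j=k_l=n/2$ is even.

If $n=6$ there are no pairs. So $\nu\geq2\tau$, and the sum in \eqref{theta} equals $2\tau$. In
general an unpaired curve contributes at least $2(n-5)-2=2n-12$ to the last two terms of
\eqref{theta}. Each curve of a pair contributes $(n/2-2)^2-2$, which is $2$ for $n=8$ and at
least $2n-12$ for $n\geq12$.
\end{proof}

Let $\Delta_+$, respectively $\Delta_-$, be the union of the horizontal components of $\Delta$
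with nonnegative, respectively negative, self-intersection. Set $n_\pm=\Delta_\pm F$ and
$\kappa_\pm=K_Y\Delta_\pm$. Components of $\Delta$ have even self-intersection, so the negative
ones have nonnegative $K_Y$-degree. This applies to all vertical components, whence
$\kappa_++\kappa_-\leq K_Y\Delta$.

\begin{lem}\label{sheets}
If $n_-\leq3$, then $\eta\leq h^0(\Delta_+,K_Y)$. If $n_-\geq4$, then
\[
\eta\leq h^0(\Delta_+,K_Y)+\Big(1-\frac3{n_-}\Big)\kappa_-+n .
\]
\end{lem}
\begin{proof}
Taking residues along $\Delta_+$, we have to bound $h^0(B,\mathcal E)$, where $\mathcal E$ is the direct image
of $\Omega^1_Y(\log(\Delta-\Delta_++A))\otimes K_Y$. On a general fibre $F$ this bundle is an extension of
$\hol(n_--4)$ by $\hol(-2)$. So $\mathcal E=0$ if $n_-\leq3$. For the same reason, a nonzero section
over $F$ has nonzero residue at four or more points of $\Delta_-\cap F$. An $i$-dimensional space of
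sections over $F$ therefore has nonzero residues at $i+3$ or more points.

Give each point of $\Delta_-\cap F$ the weight $K_Y\Delta'/F\Delta'$, where $\Delta'$ is the
component through it. These $n_-$ weights are nonnegative and add up to $\kappa_-$. Let
$\mu_1\geq\mu_2\geq\cdots$ be the Harder--Narasimhan slopes of $\mathcal E$, with multiplicities.
There is a subbundle of rank at least $i$ and minimal slope $\mu_i$. If its residue along
$\Delta'$ is nonzero, its pull back to $\Delta'$ maps nontrivially to $K_Y|_{\Delta'}$, and so
$K_Y\Delta'\geq\mu_i\,F\Delta'$. Thus $\mu_i$ is at most the $(i+3)$-th largest weight. Now use
$h^0(\mathcal E)\leq\sum\max\{0,\mu_i+1\}$.
\end{proof}

\begin{teo}\label{thmH}
In a critical sequence of type {\rm (H)} we have $g=2$, and all but finitely many terms satisfy
\[
K^2=2\chi+6(b-1)+\tau,\qquad m\leq7\chi-7(b-1)-2\tau .
\]
\end{teo}
\begin{proof}
By the index theorem, either $\Delta_+$ is irreducible with $\Delta_+^2>0$, or all its
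components have self-intersection $0$. Note that $h\ges0$ by Lemma \ref{lattice}. There are
three cases.

{\it Case 1: $\Delta_+^2=0$ or $\kappa_+\geq0$.} The degree of $K_Y$ on each component
$\Delta'$ of $\Delta_+$ lies between $-2$ and $2g(\Delta')-2$. Hence $\kappa_+\ges0$ and
$h^0(\Delta_+,K_Y)\les\frac12\kappa_+$. Put $X=\frac12K_Y\Delta$ and $\theta=1-\frac6n$. Lemma
\ref{sheets} gives $\eta\les(1+\theta)X$. Proposition \ref{inv} and \eqref{as} give
\[
m\leq 6\chi-2h-X+\eta\les6\chi-2h+\theta X .
\]
Since $m\ges7\chi$, the first inequality and the bound on $\eta$ in Proposition \ref{inv} yield
\[
X\les\eta-2h-\chi\les(\chi+\tau-6c)+h .
\]
By Lemma \ref{lattice}, $\theta(\chi+\tau-6c)\les h$ if $n\neq8$. If $n=8$, then
$\theta=\frac14$ and $\theta(\chi+\tau-6c)\les\frac32h$. So $\theta X\les2h$ and $m\les6\chi$, a
contradiction.

In the other two cases $\Delta_+^2>0$ and $\kappa_+<0$, so that $h^0(\Delta_+,K_Y)=0$.

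{\it Case 2: $n_-\geq4$.} Let $a_+=N\Delta_+$ and $s_+=\frac12\Delta_+^2$. Then
$0\leq a_+=\kappa_++s_+<s_+$ and $s_+K^2\leq a_+^2$, so $s_+>K^2$. Let $P=K_{Y|B}+\Delta_-$. We have $K_{Y|B}^2=-\nu$, and
$P\Delta_-\geq0$ is the ramification degree of $\Delta_-\ra B$. Hence
$P^2\geq\kappa_-+2cn_--\nu$.

On the other hand put $p=(n_--2)/n_+\geq 2/n$. The class $P-p\Delta_+$ is orthogonal to $F$, so its square is
nonpositive. As $P\Delta_+=\kappa_++2cn_+\leq2n$, we get $P^2\leq4np-2p^2s_+$. Therefore
$\kappa_-\les\nu-2cn_--\epsilon\chi$ for a constant $\epsilon>0$. Lemma \ref{sheets} and
Proposition \ref{inv} give
\[
m\les7\chi+(13-2n_-)c-3h-\tfrac14\epsilon\chi .
\]
If $c\leq0$, then $h\geq(n-6)|c|$ by Lemma \ref{lattice}, and $2n_--13\leq3(n-6)$. So
$(13-2n_-)c\les3h$ whatever the value of $c\leq1$, and we have again a contradiction.

{\it Case 3: $n_-\leq3$.} Here $\eta=0$ and $m\leq7\chi+7c-\nu-3h$. If $g\geq3$, then
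$h\ges\chi/3$, which is impossible. If $g=2$, Lemma \ref{lattice} and \eqref{defh} give the
statement.
\end{proof}

\section{One-forms twisted by the canonical system}\label{forms}

In sections \ref{forms}--\ref{bir} we consider a critical sequence of type (N) or (G), and we
shall reach a contradiction.

In type (G) let $\Phi=0$. In type (N) let $\Phi$ be the sum of three general fibres. Set
\[
V=H^0(K+\Phi),\qquad r=\dim V\approx\chi+q,\qquad |K+\Phi|=|M|+Z,
\]
where $Z$ is the fixed part. Let $\pi:\tS\ra S$ resolve the base points of $|M|$, and let $\tM$ be
the moving part on $\tS$. We get a morphism $\varphi:\tS\ra\Sigma\subset\PP=\PP^{r-1}$.

In type (N), the direct image of the relative dualizing sheaf is nef \cite{Fu}. So $V$ surjects onto
$H^0(\omega_F)\oplus H^0(\omega_{F'})$ for any two smooth fibres $F\neq F'$. Hence $\varphi$ is
birational and $Z\cap\Phi=\emptyset$. In type (G), $\varphi$ is generically finite by Lemma
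\ref{noruling}.

Let $\omega\in V$ be general. It defines an integral curve $C\in|M|$, with normalization
$\tC\in|\tM|$. We use the notation
\begin{gather*}
x=M^2,\quad y=M(K-M),\quad u=K(K-M),\\
d=\tM^2,\quad\beta=x-d,\quad z=K_{\tS}\tM-d .
\end{gather*}
Then $y,u\ges0$, and
\begin{equation}\label{nums}
K^2=d+\beta+y+u,\quad y+\beta\leq z\leq y+2\beta,\quad g(\tC)-1=d+\tfrac z2 .
\end{equation}
Let $q'\leq q$ be the dimension of the kernel of $\omega:H^1(\hol_S)\ra H^1(M)$. This map factors
through $H^1(\tS,\tM)$, so
\[
h^0(\tC,\tM)\leq h^0(C,M)=r-1+q' .
\]

If $\varphi$ is not birational, Lemma \ref{noruling} gives $d\ges4r$. If $\varphi$ is
birational, Castelnuovo's bound $g(\tC)\leq\sum_{i\geq1}\max\{0,d-1-i(r-3)\}$ gives
\begin{equation}\label{castel}
d\ges3r,\qquad\text{and}\qquad d\ges3r+\tfrac z4\quad\text{if } d\les4r .
\end{equation}
In particular $K^2\ges3\chi$ in all cases.

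\begin{prop}\label{fixed}
Put $\gamma=0$ if $\varphi$ is birational, and $\gamma=\frac12(u+u^2/K^2)$ otherwise. Then
$h^1(T_S(Z))\geq m-\gamma-3$.
\end{prop}
\begin{proof}
We bound the kernel of $\Der\ra H^1(T_S(Z))$. The divisor $K-Z=M-\Phi$ is big, so $H^0(T_S(Z))=0$ by
(F1). Hence an element $\partial$ of the kernel has a unique extension to a derivation $D$ of
$\kk(S)$ such that the $D-\partial_\alpha$ are local sections of $T_S(Z)$. Since
$h^0(\hol_\Phi(\Phi))\leq3$, we may assume that $D$ is tangent to $\Phi$, at the cost of three linear
conditions.

For any $\omega_1\in V$ the Lie derivative is
\[
L_D\omega_1=L_{\partial_\alpha}\omega_1+d\big((D-\partial_\alpha)\lrcorner\,\omega_1\big).
\]
It is regular outside $\Phi$, because $\omega_1$ vanishes on $Z$, and it has at most simple poles on
$\Phi$. So $L_DV\subset V$. Therefore $D$ preserves the rings $\kk[V/\omega_1]$, i.e., it induces a derivation of
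$\hol_\Sigma$. If $\varphi$ is birational, then $\partial=0$ by Lemma \ref{rigid}.

Assume that $\varphi$ is not birational, so $\Phi=0$. Work on $\tS$, and let $\tilde Z$ be the
fixed part of $|K_{\tS}|$. Take the $\partial_\alpha$ regular on $\tS$. The forms
$\lambda_\alpha=(D-\partial_\alpha)\lrcorner\,\omega$ are regular and vanish along $\tC$, and their
differences vanish along $\tilde Z$. So for each component $R$ of $\tilde Z$ not contracted by
$\varphi$ they define a holomorphic $1$-form $\lambda_R$ on the normalization of $R$, vanishing on
$\tC\cap R\neq\emptyset$. Such forms span a space of dimension $\max\{0,g(R)-1\}$ at most. Exceptional curves
are rational, and for $R\subset Z$ we have $R^2\leq(KR)^2/K^2\leq KR\cdot u/K^2$. By adjunction, the sum of
these dimensions is at most $\gamma$. It remains to show that $\partial=0$ if all the $\lambda_R$ vanish.

Suppose that $D$ has a pole along a noncontracted curve $R$; then $R\subset\tilde Z$. The derivation $D$ is regular
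on the normalization of $\Sigma$ \cite{Se}. At a general point of $R$, the map to this normalization is
$(t,w)\mapsto(t,w^k)$ in \'etale coordinates. Thus
\[
D-\partial_\alpha=f\,w^{1-k}\,\partial_w+(\text{regular}),\qquad f|_R\neq0 .
\]
Let $l\geq k-1$ be the order of $\omega$ along $R$. If $l>k-1$, then $L_D\omega$ has order $l-k<l$, which is
impossible for an element of $V$. So $l=k-1$, and then $\lambda_R\neq0$.

If all the $\lambda_R$ vanish, $D$ is therefore regular in codimension one on the Stein factorization of
$\varphi$. This surface is normal, so $D$ is regular on it and Lemma \ref{rigid} applies.
\end{proof}

\begin{df}
Let $W=H^0(\Omega(K-Z))\subset H^0(\Omega(M))$, and let $W_C$ be its restriction to $C$. Put
\[
e=K^2-3\chi-\gamma-q .
\]
\end{df}

We have $\chi(\Omega(L))=L^2+K^2-10\chi$ for every divisor $L$. By Serre duality, Proposition
\ref{fixed} and $m\ges7\chi$, we find
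\begin{equation}\label{dimW}
\dim W\ges x+e+q,\qquad\dim W_C\geq\dim W-q\ges x+e .
\end{equation}

Let $\Pi=\langle\omega,\omega'\rangle\subset V$ be a very general pencil. Its base scheme
$\Gamma_0\subset C$ has length $x$. It consists of a set $\Gamma$ of $d$ reduced moving points, and of a
scheme of length $\beta$ at the base points of $|M|$. By the {\it rank} of a space of sections on a finite
set we mean the dimension of its image under evaluation. Let $W_\Pi\subset W$ be the subspace vanishing on
$\Gamma_0$, and let $\ell$ be the dimension of its restriction to $C$.

\begin{lem}\label{isotropic}
We have $e\les\ell$, and the rank of $W$ on $\Gamma$ is $\ges d+e-\ell$.
\end{lem}
\begin{proof}
Since $\det\Omega(M)|_C=\omega_C(\Gamma_0)$, the sum of the residues of $w\wedge w'$ is a nondegenerate
alternating form on the $2x$-dimensional space $H^0(\Omega(M)|_{\Gamma_0})$. By the residue theorem
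the image of $W_C$ is isotropic. So $\dim W_C-\ell\leq x$. The part of this image which vanishes on $\Gamma$
is isotropic in a nondegenerate summand of dimension $2\beta$, so it has dimension at most $\beta$. Now use
\eqref{dimW}.
\end{proof}

\begin{lem}\label{line}
Let $P\subset\Omega$ be a line bundle, and $\Lambda$ a nef divisor with $P+K-Z-\Lambda$ effective. Then, for
$i=0,1$,
\[
h^0(\tC,\pi^*\Lambda-i\tM)\les\max\Big\{\tfrac34K^2-\tfrac i2d,\ \ K^2-\tfrac12d-id\Big\}-\tfrac u2 .
\]
\end{lem}
\begin{proof}
By (F1), $K\Lambda\les\frac32K^2-u$. By (F3), $\Phi\Lambda$ is bounded, so $M\Lambda\les K\Lambda$. Finally
$g(\tC)\ges\frac12(K^2+d-u)$ by \eqref{nums}. Apply (F4).
\end{proof}

\begin{prop}\label{three}
After passing to a subsequence, one of the following holds:
\begin{itemize}
\item[(a)] $\ell\les r+q'+\frac y2$;
\item[(b)] $\ell\leq h^0(\tC,\pi^*\Lambda-\tM)$ for some $\Lambda$ as in Lemma \ref{line};
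\item[(c)] $\ell\les\max\{\frac9{10}\chi,\ \frac12K^2-\frac{11}{10}\chi\}$.
\end{itemize}
\end{prop}
\begin{proof}
We may assume $\ell>0$. Division by $\omega'$ embeds $W_\Pi|_C$ in $H^0(C,\Omega|_C)$. If the latter space
is not contained in a rank one subsheaf, then (F2) and Riemann--Roch give
\[
\ell\leq h^0(C,K)+1=h^0(C,M)+\tfrac y2+1,
\]
which is (a).

Assume then that $H^0(C,\Omega|_C)$ has generic rank one for general $C$. The wedge product of two elements of
$W_\Pi$ vanishes on every general curve of $\Pi$, hence on $S$. So $W_\Pi\subset H^0(P+K-Z)$, for a
saturated line bundle $P=P_\Pi\subset\Omega$ determined by $\Pi$. The variety of pairs $(\Pi,p)$ with
$p\in\Gamma$ is irreducible. Therefore the map $P\ra\Omega$ vanishes either at no point of $\Gamma$ or at all
of them.

In the first case the elements of $W_\Pi$ vanish on $\Gamma$ also as sections of $P+K-Z$. Subtract from this
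divisor the fixed components of $W_\Pi$ which do not meet $\Gamma$, and call the result $\Lambda$. The
remaining fixed components pass through very general points of $S$, so $\Lambda$ is nef. This gives (b).

In the second case choose general points $p_1,\dots,p_{r-3},a_1,a_2$ of $S$. For $i=1,2$ let $\Pi_i$ be the
pencil through $p_1,\dots,p_{r-3},a_i$, and put $P_i=P_{\Pi_i}$. Each $\Pi_i$ is a general pencil, and their
common member is a general curve $C$. The subsheaves $P_1,P_2$ are numerically equivalent. They are distinct,
since $P_2\ra\Omega$ vanishes at $a_2$ and $P_1\ra\Omega$ does not. They agree generically along $C$, where both
are spanned by $H^0(C,\Omega|_C)$.

Hence the divisor of $P_1\otimes P_2\ra\hol_S(K)$ has the form $C+D$ with $D$ effective, and it has multiplicity
at least $2$ at each $p_j$. So $D$ passes through $r-3$ general points. As these vary, $D$ describes a family of
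dimension at least $r-3$, and therefore $h^0(D)\geq r-2-q\approx\chi$.

We may assume that $K^2/\chi$ has a limit $t\geq3$. Lemma \ref{noether} gives
$KD\ges\min\{3,\sqrt{2t}\}\chi$. From $2P\equiv K-M-D$ we get
\[
K(P+K-Z)\les K^2-\tfrac12KD\les\lambda\chi,\qquad\lambda:=t-\tfrac12\min\{3,\sqrt{2t}\}.
\]
By Lemma \ref{noether} again, $\ell\les\max\{\lambda/3,\ \lambda^2/2t\}\,\chi$. If $t\leq4$, then $\lambda\leq2.6$ and
$\lambda/t\leq0.65$, so the maximum is below $0.9$. If $t\geq4$, then $\lambda\leq t-1.41$, and the maximum is below
$t/2-1.1$. This is (c).
\end{proof}

\section{Surfaces with nonbirational canonical map}\label{nonbir}

\begin{teo}\label{thmG}
There is no critical sequence of type {\rm (G)} with $\varphi$ not birational.
\end{teo}
\begin{proof}
Here $d\ges4r\approx4\chi+4q$. From $(K^2-u)^2=(KM)^2\geq K^2d$ and $K^2\leq9\chi$ we get $u\les\frac13K^2$.
Hence $\gamma\les\frac23u$. Moreover $y=u-Z^2\geq u-u^2/K^2\ges\frac23u$, so that
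$\gamma\les\frac25(y+u)\leq\frac25(K^2-d)$.

We combine $e\les\ell$ with Proposition \ref{three}. In case (c) we have
$e\ges\frac35K^2+\frac25d-3\chi-q\ges\frac35K^2-\frac75\chi$. This forces $K^2\les3\chi$, which is false. In case (b), the second
alternative of Lemma \ref{line} gives $\frac32d\les3\chi+q+\frac u6\les\frac72\chi+q$, which is false too. The
first alternative, respectively case (a), gives
\[
\tfrac34d+\tfrac14(\beta+y)+\tfrac1{12}u\les3\chi+q,\qquad\text{resp.}\qquad
d+\beta+\tfrac12y+\tfrac13u\les4\chi+3q .
\]
Either inequality implies
\[
K^2\approx d\approx4\chi,\qquad q\approx0 .
\]
By Lemma \ref{noruling}, $\varphi$ has degree $2$ and $\deg\Sigma\approx2\chi$.

Let $\iota$ be the covering involution, and use the notation of section \ref{hyp}. It acts on $V$ by a sign. If
the sign were $+1$, then $\Sigma$ would be the birational canonical image of $Y$, and Castelnuovo's bound would give
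$\deg\Sigma\ges3\chi$ as in \eqref{castel}. So $p_g(Y)=0$ and $c\approx0$. By \eqref{as},
$K_YN\approx-\tau/2$. Lemma \ref{noruling} and \eqref{defh} then give
\[
\tau\approx0,\qquad K_YN\approx0,\qquad a\approx4\chi,\qquad h\approx\chi .
\]
Proposition \ref{inv} now yields $\eta\les4\chi$, and hence $\nu\les\chi$.

The exact sequence of $T_Y(-\log(\Delta+A))\subset T_Y$ gives a second estimate,
\[
m\leq2\nu-6c+h^2(T_Y)+h^0(\hol_\Delta(\Delta)).
\]
The number $h^2(T_Y)=h^0(\Omega^1_Y\otimes K_Y)$ is zero if $Y$ is ruled. Otherwise, by (F1) and (F2), it is at
most $h^0(D)+1$ for a divisor $D$ with $ND\leq3NK_Y\approx0$. Applying Lemma \ref{noether} to the pull back of $D$, we get
$h^2(T_Y)\approx0$.

Let $R_i$ be a component of $R$, with $a_i=KR_i$ and $s_i=R_i^2$. Its contribution to $h^0(\hol_\Delta(\Delta))$
is $0$ if $s_i<0$, and at most $1\leq a_i$ if $s_i=0$. At most one component has $s_i>0$. For that one
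$s_i\leq a_i^2/K^2\les a_i$, and by (F4) it contributes at most $\max\{s_i,\frac12(3s_i-a_i)\}+1\les a_i$. Thus
$h^0(\hol_\Delta(\Delta))\les a\approx4\chi$. We conclude that $m\les6\chi$, a contradiction.
\end{proof}

\section{Surfaces with birational canonical map}\label{bir}

In this section $\varphi$ is birational, so $\gamma=0$ and $e\approx K^2-3r+2q$.

The monodromy of $\Gamma$, as $\omega'$ varies, is the full symmetric group \cite{ACGH}. Hence a space of sections
chosen independently of $\omega'$ has the same rank on any two subsets of $\Gamma$ of the same cardinality. Any $r-2$
points of $\Gamma$ impose independent conditions on $V$, and are general points of $\tC$ (and of $S$, if $\omega$
varies too).

\begin{lem}\label{growth}
Let $U\neq0$ be a space of sections of a rank $k$ bundle on $\tC$, generating it at the points of $\Gamma$.

1) $\dim VU\geq\dim U+(\text{rank of $VU$ on }\Gamma)$.

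2) If $\Gamma'\subset\Gamma$ has $i(r-3)$ points, the rank of $V^iU$ on $\Gamma$ is at least $k|\Gamma'|$ plus the rank
of $U$ on $\Gamma\setminus\Gamma'$.

3) If $k=1$, then $\dim VU\ges\dim U+r+\min\{\dim U,r\}$.

4) If $U\subset H^0(K_{\tC})$ has codimension $i\leq q$, then $VU$ has codimension $\les2i+q'$ in
$H^0(K_{\tC}+\tM)$.
\end{lem}
\begin{proof}
1) holds because $\omega'U$ vanishes on $\Gamma$. Any set of at most $r-3$ points of $\Gamma$ is the exact zero set
in $\Gamma$ of an element of $V$. So $V^i$ separates the points of $\Gamma'$, and contains an element whose zero set
in $\Gamma$ is $\Gamma'$. This gives 2).

In 3) and 4) we take $\omega'$ general with respect to $U$. For 3), the rank of $U$ on $\Gamma\setminus\Gamma'$ is at
least $\min\{\dim U,r-2\}$; apply 1) and 2). For 4), the rank of $H^0(K_{\tC})$ on $\Gamma$ is
$d+1-h^0(\tC,\tM)\ges d-r-q'$. By 2), the rank of $VU$ on $\Gamma$ is $\ges d-q'-i$. Now apply 1).
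\end{proof}

\begin{lem}\label{window}
We have $\ell\les r+q'+\frac y2$, and
\[
3r+\tfrac z4\les d,\quad d+\tfrac z2\les4r-q,\quad z\les\tfrac43\chi,\quad K^2\les2d,\quad q'\les\tfrac13\chi .
\]
\end{lem}
\begin{proof}
We show first that $\ell\les r$ in cases (b) and (c) of Proposition \ref{three}.

In case (b) suppose $\ell\geq r$. Lemma \ref{growth}, 3) gives $h^0(\tC,\pi^*\Lambda)\ges\ell+2r$. By Lemma
\ref{line},
\[
K^2-3r\les\ell\les\max\{\tfrac34K^2,\ K^2-\tfrac12d\}-2r .
\]
The second alternative would give $d\les2r$. The first gives $K^2\les4r$, and then $\ell\les r$.

In case (c), either $\ell\les\frac9{10}\chi$, or $K^2-3\chi-q\les\ell\les\frac12K^2-\frac{11}{10}\chi$. The latter
implies $\ell\les\frac45\chi+q\les r$.

The first assertion is proved. With $e\les\ell$ it gives
\begin{equation}\label{win}
d+\beta+\tfrac y2+u\les4r-2q+q'\leq4r-q .
\end{equation}
Together with \eqref{nums} and \eqref{castel}, this implies the first four displayed inequalities, and also $q\les r$.

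Finally consider the birational series $H^0(C,M)$. Its dimension is $\les2r$, while $g(\tC)\ges3r$. By (F4), its moving
part has degree at least $2h^0(C,M)-2$. Castelnuovo's lemma then gives $h^0(C,2M)\geq3h^0(C,M)-3$. As $2M|_C$ is
contained in $\omega_C(\Phi)$ and $p_a(C)=x+\frac y2+1$, we get $x+\frac y2\ges3r+3q'$. Comparing with \eqref{win}, we find
$2q+2q'\les r$. So $3q'\leq q+2q'\les\chi$.
\end{proof}

Let $\rho(t)$ be the rank of $W$ on $t$ points of $\Gamma$. It is a concave function with increments $2$, $1$ or $0$. Let
$j$ be the largest integer $\leq r-2$ with $\rho(j)=2j$. Then $\rho(t)\geq\min\{2t,\ t+j,\ \rho(d)\}$. By \eqref{dimW} and
Lemmas \ref{isotropic} and \ref{window},
\begin{equation}\label{ranks}
\dim W_C\ges2d-3r+z+2q,\qquad\rho(d)\ges2d-4r+\tfrac z2+q .
\end{equation}

\begin{lem}\label{balanced}
$j\ges\min\{r,\ \frac54d-3r+2q\}$.
\end{lem}
\begin{proof}
Suppose $j<r-2$. The sections in $W$ vanishing at $j$ general points form a space of dimension $\dim W-2j\ges r$. By the
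choice of $j$, they lie in $P+K-Z$ for a saturated line bundle $P\subset\Omega$.

If one of the points is moved, the old and the new space have a common nonzero element. So $P$ does not depend on the
points. The $j$ general points impose $j$ conditions on $W\cap H^0(P+K-Z)$, hence this space has dimension
$\dim W-j$. Apply Lemma \ref{line} to its moving part, recalling that $K^2\les2d$. We get
$\dim W-j\les q+\frac34K^2$. By \eqref{dimW}, $j\ges x+e-\frac34K^2\ges\frac54d-3r+2q$.
\end{proof}

Write $T=T_{\tS}$. For $i=0,1$ let $I_i$ be the image of the restriction map
\[
H^1(\tS,T(-i\tM))\ra H^1(\tC,T(-i\tM)).
\]
These spaces measure the deformations of the first two infinitesimal neighbourhoods of $\tC$.

\begin{prop}\label{neigh}
$\dim I_i\les\frac83\chi-q$ for $i=0,1$.
\end{prop}
\begin{proof}
We view $W$ inside $H^0(\Omega^1_{\tS}(K_{\tS}))$. By Serre duality, $I_i$ annihilates the restrictions to $\tC$ of the
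global sections of $\Omega^1_{\tS}(K_{\tS}+(i+1)\tM)$. In particular it annihilates $V^{i+1}W_C$. Riemann--Roch on $\tC$ gives
\[
\dim I_i\leq(3+2i)d+2z+h^0(\tC,T(-i\tM))-\dim V^{i+1}W_C .
\]

Let $\rho_1,\rho_2$ be the ranks on $\Gamma$ of $VW$ and $V^2W$. The normal bundle sequence shows that
$h^0(\tC,T(-\tM))\leq1$. By the residue theorem, the values on $\Gamma$ of $H^0(\tC,T)$ are orthogonal to those of
$V^2W$. So $h^0(\tC,T)\leq1+2d-\rho_2$. By Lemma \ref{growth}, 1), we obtain for both values of $i$
\[
\dim I_i\leq5d+2z+1-\dim W_C-\rho_1-\rho_2 .
\]
Lemma \ref{growth}, 2) and \eqref{ranks} give
\begin{align*}
\rho_1&\ges2r+\min\{2d-4r+\tfrac z2+q,\ d-r+j\},\\
\rho_2&\ges4r+(d-2r+j),
\end{align*}
where we used $j\les r\les d-2r$. Substituting, and using $d+\frac z2\les4r-q$, we find
\[
\dim I_i\les\max\{3r-j+\tfrac z2-3q,\ \ d+z-2j-2q\}\les4r-2j+\tfrac z2-3q .
\]
If $j\approx r$, the right hand side is $\les2\chi+\frac z2-q\les\frac83\chi-q$. Otherwise
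$j\ges\frac34r+\frac5{16}z+2q$ by Lemmas \ref{balanced} and \ref{window}, and the right hand side is
$\les\frac52\chi-q$.
\end{proof}

It remains to bound the deformations which fix these neighbourhoods. Let $\NN$ be the normal sheaf of $\varphi$, defined by
\[
0\ra T\ra\varphi^*T_\PP\ra\NN\ra0,
\]
and let $U$ be the quotient of $H^0(\NN(-2\tM))$ by the subspace of torsion sections.

\begin{lem}\label{normal}
$m\les\dim I_0+\dim I_1+\dim U+2q+2q'$.
\end{lem}
\begin{proof}
Let $\KK=\ks(\Der)\subset H^1(T)$, a space of dimension $m$. The classes in $\KK$ which come from $H^1(T(-2\tC))$ form a
subspace of codimension at most $\dim I_0+\dim I_1$.

The obstruction to lifting such a class to $H^0(\NN(-2\tC))$ lies in $H^1(\varphi^*T_\PP(-2\tM))$. By the Euler sequence
and $H^1(-\tM)=0$, this space is dual to the cokernel of
\[
V\otimes H^0(K_{\tS}+\tM)\ra H^0(K_{\tS}+2\tM).
\]
The cokernel can be computed on $\tC$, where $H^0(K_{\tS}+\tM)$ restricts to a subspace of codimension $q$ of
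$H^0(K_{\tC})$. By Lemma \ref{growth}, 4), its dimension is $\les2q+q'$.

It now suffices to show that the classes in $\KK$ which are coboundaries of torsion sections of $\NN$ span a space of
dimension at most $q'$. Fix a basis of $V$, and extend $\partial\in\Der$ to the derivation of $\hol_\PP$ which kills the
coordinates. Comparing it with the $\partial_\alpha$, we get a section $n_\partial\in H^0(\NN)$ with coboundary
$\ks(\partial)$. If a torsion section $n$ has the same coboundary, then $n_\partial-n\in H^0(\varphi^*T_\PP)$.

The quotient $H^0(\varphi^*T_\PP)/H^0(T_\PP)$ embeds in the kernel of $H^1(\hol_{\tS})\ra V^*\otimes H^1(\tM)$, so it has
dimension at most $q'$. Suppose that $n_\partial-n$ is zero in this quotient. We can then correct the extension of $\partial$
by a vector field on $\PP$ so that it becomes tangent to $\Sigma$. Lemma \ref{rigid} gives $\partial=0$.
\end{proof}

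\begin{lem}\label{last}
$\dim U\les\frac56\chi-\frac12q'$.
\end{lem}
\begin{proof}
Let $U_C$ be the image of $U$ in the fibre of $\NN(-2\tM)$ at the generic point of $\tC$. Let $k$ be the rank of the span of
$U_C$ over $\kk(\tC)$; we may assume $k\geq1$.

The coboundary maps $V\cdot H^0(\NN(-2\tM))$ to $H^1(T(-\tM))$, and from there to $I_1$. An element of the kernel lifts, on
$\tC$, to a section of $\varphi^*T_\PP(-\tM)$. The space $H^0(\tC,\varphi^*T_\PP(-\tM))$ contains $V^*$, and the quotient is
dual to the cokernel of $V\otimes H^0(K_{\tC})\ra H^0(K_{\tC}+\tM)$. So the quotient has dimension $\les q'$, by Lemma
\ref{growth}, 4).

The vectors of $V^*$ whose generic value in $\NN(-\tM)$ lies in the span of $VU_C$ belong to a subspace of
$V^*\otimes\kk(\tC)$ of rank $k+3$. They therefore span at most $k+3$ dimensions over $\kk$. We conclude, by Proposition
\ref{neigh}, that
\[
\dim VU_C\les\dim I_1+q'+k\les\tfrac83\chi-q+q'+k .
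\]

If $k\geq2$, apply (F2) to the graded pieces of a full flag in the span of $U_C$. We get
$\dim VU_C\geq\dim U_C+k(r-2)$, and hence $\dim U_C\les\frac23\chi-2q$.

If $k=1$, Lemma \ref{growth}, 3) gives $\dim U_C+r+\min\{\dim U_C,r\}\les\frac83\chi-q+q'$. This excludes $\dim U_C\geq r$,
and so $2\dim U_C\les\frac53\chi-2q+q'$.

In both cases $\dim U_C\les\frac56\chi-\frac12q'$, which is smaller than $r-1$. Finally, $U$ does not depend on $C$, and
$\tC$ passes through $r-1$ general points of $\tS$. Hence $\dim U_C\geq\min\{\dim U,r-1\}$, and $\dim U=\dim U_C$.
\end{proof}

\begin{teo}\label{thmB}
There is no critical sequence of type {\rm (N)} or {\rm (G)} with $\varphi$ birational.
\end{teo}
\begin{proof}
By Proposition \ref{neigh} and Lemmas \ref{normal}, \ref{last} and \ref{window},
\[
m\les2\big(\tfrac83\chi-q\big)+\big(\tfrac56\chi-\tfrac12q'\big)+2q+2q'
=\tfrac{37}6\chi+\tfrac32q'\les\tfrac{20}3\chi ,
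\]
contradicting $m\ges7\chi$.
\end{proof}

\section{The components of maximal dimension}

\begin{teo}\label{gap}
There are constants $\varepsilon>0$ and $\chi_0$ with the following property. Let $\MM$ be an irreducible component of the
moduli space of surfaces of general type, with $\chi\geq\chi_0$ and $\dim\MM\geq(7-\varepsilon)\chi$. Then the general surface
of $\MM$ has a genus $2$ fibration over a curve of genus $b$, and
\[
\dim\MM\leq7\chi-7(b-1)-2\tau ,
\]
where $\tau=K^2-2\chi-6(b-1)\geq0$.
\end{teo}
\begin{proof}
Otherwise there is a critical sequence none of whose terms satisfies the conclusion. By Theorems \ref{thmG} and \ref{thmB} it
has a subsequence of type (H). This contradicts Theorem \ref{thmH}, since a fibration on the geometric generic surface spreads
out to the general surface of $\MM$.
\end{proof}

\begin{teo}\label{main}
For each sufficiently large $\chi$, the maximum of $m(S)$ over all minimal surfaces of general type with $\chi(\hol_S)=\chi$ is
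$7\chi+7$. It is attained only if $K^2=2\chi-6$. In particular there is a constant $C$ such that $m(S)\leq7\chi+C$ for all
surfaces of general type.
\end{teo}
\begin{proof}
Theorem \ref{gap} gives $m(S)\leq7\chi+7$ for large $\chi$. Equality forces $b=\tau=0$, that is, $K^2=2\chi-6$.

To see that the value is attained, consider Horikawa's double covers of $\mathbb F_0$ and $\mathbb F_1$ \cite{Ho}. They are
branched on a smooth curve in $|6\sigma+2kF|$, where $\sigma$ is a minimal section and $k$ is large. The double cover is the
canonical map, so the surface determines the branch curve up to the automorphism group of the base, which has dimension $6$ in
both cases. For $\mathbb F_0$ we get $\chi=2k-1$ and $(14k+6)-6=7\chi+7$ moduli. For $\mathbb F_1$ we get $\chi=2k-4$ and
$(14k-15)-6=7\chi+7$ moduli.

The last assertion follows because surfaces of general type with bounded $\chi$ form finitely many families.
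\end{proof}

\begin{oss}
The inequality of Theorem \ref{gap} can be written as $\dim\MM\leq11\chi-2K^2+5(b-1)$. It shows that a component with
$\chi\geq\chi_0$ and at least $(7-\varepsilon)\chi$ moduli has $2\tau+7b\leq\varepsilon\chi+7$. So all these components lie in a
narrow sector along the Noether line, and their general surfaces are described by the genus $2$ structure theorem of \cite{CP}.
\end{oss}

\end{document}
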